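\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title[Mean-field limit for relativistic vortices]{Mean-field limit for relativistic Ginzburg--Landau vortices and strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vortices of the Ginzburg--Landau wave equation are expected to move like relativistic charges in two space dimensions, and like strings coupled to a Kalb--Ramond field in three. We prove this for well-prepared data, as long as the limiting flow is smooth. When the number of vortices is of order $|\log\eps|$, the limit is the relativistic pressureless Euler--Maxwell system in the plane, and the corresponding string fluid in space. With fewer vortices, including a single one, we obtain the Lorentz and Kalb--Ramond force laws in an incident wave. The proof uses a renormalized modulated energy in which the Lorentz terms cancel by skew-symmetry. The main new ingredient is a bound on the transverse stress that is linear in the energy excess. It follows from a virial identity and an entropy estimate across scales, and needs no control of the distances between vortices.
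\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the motion of many quantized vortices at speeds comparable to the speed of light. Starting from a Lorentz invariant field equation without cutoff, we derive the coupled dynamics of the vortices and of the waves that they generate.

\subsection{The Ginzburg--Landau wave equation}
Let $d\in\{2,3\}$ and consider, for $u:\R^{1+d}\to\mathbb C$,
\begin{equation}\tag{GL$\eps$}\label{GL}
\partial_t^2u-\Delta u+\eps^{-2}(|u|^2-1)u=0 .
\end{equation}
Smooth data give global smooth solutions, by \cite{Jorgens} and finite speed of propagation. Indices are raised with $g=\operatorname{diag}(-1,1,\dots,1)$, repeated indices are summed, and $|\cdot|$ is the Euclidean norm. We write $\la z,w\ra=\operatorname{Re}(\bar zw)$ and
\[
L=|\log\eps|,\qquad \lambda=L/2,\qquad W=\frac{(1-|u|^2)^2}{4\eps^2}.
\]
The \emph{vorticity} is the closed two-form
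\[
\mu=d\la iu,du\ra,\qquad \mu_{\alpha\beta}=2\la i\partial_\alpha u,\partial_\beta u\ra .
\]
It concentrates on points if $d=2$ and on curves, called strings, if $d=3$. A vortex of degree one has circulation $2\pi$. To leading order its mass (per unit length if $d=3$) is $2\pi\lambda$.

\subsection{The mean-field limit}
A phase gradient accelerates a vortex at a rate of order one when its size is of order $\lambda$. A family of $N$ vortices creates a phase gradient of size $N$. Inertia, interaction and radiation are therefore in balance when $N\sim L$.

Let $a$ be a real one-form, the expected limit of $\lambda^{-1}\la iu,du\ra$. Let $\nu$ be a two-form which, at each point, is the wedge product of two orthonormal spacelike covectors. Its kernel $\Pi$ is a timelike plane of dimension $d-1$, and $\Pi_{\alpha\beta}$ denotes the orthogonal projector onto it. If $\Pi$ is integrable, its leaves have the mean curvature vector $H=g^{AB}(X_A\cdot\partial X_B)^{\rm normal}$, where $(X_A)$ is an orthonormal frame of $\Pi$. The limiting system is
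\begin{equation}\tag{KR}\label{KR}
\begin{cases}
\partial^\alpha a_\alpha=0,\qquad da(X,\cdot)=0\ \text{ for all }X\in\Pi,\\[1mm]
\Pi\text{ is integrable},\qquad H_\beta=a^\alpha\nu_{\alpha\beta}.
\end{cases}
\end{equation}
Let $U=\gamma(1,v)$, with $\gamma=(1-|v|^2)^{-1/2}$, be the normalized projection of $\partial_t$ onto $\Pi$.

For $d=2$, orient $\nu$ so that $\nu_{12}>0$. Write $a=B\,dt+E^\perp\cdot dx$, where $E^\perp=(-E_2,E_1)$, and $\dv E=\theta\rho$ with a coupling constant $\theta\ge0$. Then \eqref{KR} is the relativistic pressureless Euler--Maxwell system
\begin{equation}\tag{EM}\label{EM}
\begin{cases}
\partial_t\rho+\dv(\rho v)=0,\qquad (\partial_t+v\cdot\nabla)(\gamma v)=E-Bv^\perp,\\[1mm]
\partial_tE+\nabla^\perp B=-\theta\rho v,\qquad \partial_tB+\curl E=0,\qquad \dv E=\theta\rho .
\end{cases}
\end{equation}
For $d=3$, each leaf is a Nambu--Goto string driven by the Kalb--Ramond force. The field strength is the Hodge dual of $a$, and the strings are its source.

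\subsection{Previous literature}
The electrodynamics of planar vortices was derived formally by Neu \cite{Neu}. The description of strings goes back to \cite{KalbRamond,LundRegge,DavisShellard} and is the standard model of global cosmic strings \cite{VS}.

For a fixed number of planar vortices, Lin \cite{Lin} and Jerrard \cite{J99} proved Newton's law with the Coulomb force. Their vortices have speeds of order $L^{-1/2}$, so relativistic inertia and retardation disappear in the limit. At relativistic speeds, Jerrard \cite{J11} derived timelike minimal surfaces, which corresponds to one string and $a=0$. See also the conditional result of Bellettini--Novaga--Orlandi \cite{BNO}, the work \cite{CJ} on the abelian Higgs model, and \cite{GSJ} on accelerating scalar fronts. We know of no earlier proof of the force law for relativistic vortices, and of no earlier mean-field limit for \eqref{GL}.

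For the parabolic and Schr\"odinger equations, mean-field limits were obtained by Kurzke--Spirn \cite{KS} and Jerrard--Spirn \cite{JSp} for very slowly growing $N$. Serfaty \cite{S17} and Duerinckx--Serfaty \cite{DS} then reached much larger $N$ with a modulated energy. In their conservative case $N\gg L$, so that the mass of the vortices is negligible. We borrow from them the covariant derivative along the limiting current, and the subtraction of the self-energy. On the particle side, the derivations of Vlasov--Maxwell dynamics in \cite{Golse,Laz} use rigid extended charges, which break Lorentz invariance.

Our starting point is the paper of Ben-Porat--Chen--Yuan \cite{BCY}, which builds on \cite{Brenier,S20,HKI}. They observe that the Lorentz terms drop out of a renormalized modulated energy, for an arbitrary magnetic field, by pointwise skew-symmetry. Related modulated energies for continuum models with a self-consistent field appear in \cite{BMP,Salvi}; Salvi \cite{Salvi} modulates the full stress-energy tensor, as we do.

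\subsection{New difficulties and strategy}
In \cite{BCY} the particles and their masses are given. Here they have to be extracted from the field, and this raises two issues.

\smallskip\noindent\textbf{Level of the force:}
We contract the modulated stress-energy tensor with $U$ and subtract $\lambda$ times a linear functional of $\mu$. The force that the fluctuating field exerts on the limiting vortices then drops out, since $da(U,\cdot)=0$. The force that $a$ exerts on the microscopic vortices cancels against the acceleration of $U$, by skew-symmetry. What remains is the difference between the stress-energy tensor and that of ideal vortices. A product estimate in the spirit of \cite{SS04} controls all components of this difference except the transverse stress.

\smallskip\noindent\textbf{Level of the stress:}
A vortex deformed by a small shear $s$ has energy excess of order $s^2L$, but transverse stress of order $sL$. A static estimate can thus give only the square root of the excess, and Gr\"onwall's lemma does not apply. We use the equation instead. We test the momentum balance with $\eta^2\nabla\log\varrho$, where $\varrho$ is the energy density smoothed by a Gaussian of width $\eta$. Near a cluster of vortices this field points to the centre of energy. The error is a Fisher information deficit. By de Bruijn's identity \cite{Stam}, its average over $\eta$ is an entropy difference, which is controlled because most of the energy lies near a set of codimension two. The principle that concentration constrains a divergence-free tensor is familiar from Ambrosio--Soner \cite{AS}. The argument below gives a linear form of it that tolerates a diverging number of vortices.

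\subsection{Main results}
Given $a$, set $D_\alpha=\partial_\alpha-i\lambda a_\alpha$ and
\[
Q_{\alpha\beta}=\la D_\alpha u,D_\beta u\ra,\qquad
T_{\alpha\beta}=Q_{\alpha\beta}-g_{\alpha\beta}\big(\tfrac12Q^\gamma_{\ \gamma}+W\big).
\]
In particular $T_{00}=\frac12|Du|^2+W$. Given also $\nu$, put $\Xi^{\alpha\beta\gamma}=U^\alpha\nu^{\beta\gamma}+U^\beta\nu^{\gamma\alpha}+U^\gamma\nu^{\alpha\beta}$ and
\begin{equation}\label{defJ}
\mathcal P^\alpha=-T^{\alpha\beta}U_\beta,\qquad
\mathcal C^\alpha=\tfrac12\Xi^{\alpha\beta\gamma}\mu_{\beta\gamma},\qquad
\mathcal J_\eps^\alpha=\frac{\mathcal P^\alpha-\lambda\,\mathcal C^\alpha}{N\lambda}.
\end{equation}
We call $\mathcal J^0_\eps$ the \emph{renormalized modulated energy density}. Since $\Xi$ is antisymmetric, $\mathcal C^0$ involves only the spatial part $\mu^{\rm sp}$ of $\mu$. For $d=2$ and $\nu_{12}>0$ it equals $\mu_{12}$. All limits below are taken as $\eps\to0$, and $\Phi_t$ is the flow of $v$.

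\begin{thm}\label{main}
Suppose that
\begin{itemize}
\item[(i)] $(a,\nu)$ is a smooth solution of \eqref{KR} on $[0,t_*]\times\R^d$;
\item[(ii)] $u=u_\eps$ are smooth solutions of \eqref{GL}, and $N=N_\eps$ satisfies $1\le N\le CL$;
\item[(iii)] $\mathcal J_\eps^0(0)\to0$ and $\mu^{\rm sp}(0)/N\to\mu^{\rm in}$ in $\mathcal D'(\R^d)$.
\end{itemize}
Then, for every $t\in[0,t_*]$,
\[
\mathcal J^0_\eps(t)\to0\quad\text{and}\quad \mu^{\rm sp}(t)/N\to(\Phi_t)_\#\mu^{\rm in}\qquad\text{in }\mathcal D'(\R^d).
\]
Moreover, there is a measure $\sigma\ge0$ such that
\[
\frac\mu N\to\sigma\nu,\quad \frac T{N\lambda}\to-\sigma\Pi\quad\text{in }\mathcal D'((0,t_*)\times\R^d),\qquad
\frac{\la iu,du\ra}\lambda\to a\quad\text{in }L^1_{\rm loc}([0,t_*]\times\R^d).
\]
In particular, if $N/\lambda\to\theta$, then $da=\theta\sigma\nu$.
\end{thm}

Three comments are in order.
\begin{itemize}
\item[(a)] For $\theta>0$ this is the self-consistent mean-field limit. For fixed $N$, the form $a$ is a free wave and $\mu^{\rm in}$ may be carried by points or curves. These then obey the Lorentz or Kalb--Ramond force law.
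\item[(b)] Nothing is assumed about the distances between vortices or about spatial infinity. Solutions as in (i) and data as in (iii) are constructed in Sections \ref{sec:wp} and \ref{sec:data}.
\item[(c)] The theorem gives no rate, and it stops when the smooth flow does. We do not treat $N\gg L$, nor the long times on which the mutual forces of $N\ll L$ vortices become visible.
\end{itemize}

The main step is the following estimate. It requires neither well-prepared data nor a sign for the vorticity.

\begin{thm}\label{stress}
Suppose that
\begin{itemize}
\item[(i)] $u=u_\eps$ are smooth solutions of \eqref{GL} such that, for every compact $K\subset\R^{1+d}$,
\begin{equation}\label{crude}
\int_K\big(|\partial u|^2+W\big)\le C_KL^2;
\end{equation}
\item[(ii)] $a$ is smooth with $\partial^\alpha a_\alpha=0$ on an open set $\mathcal O\subset\R^{1+d}$, and $1\le N\le CL$;
\item[(iii)] $Q/(N\lambda)$, $W/(N\lambda)$, $T/(N\lambda)$ and $\mu/N$ converge in $\mathcal D'(\mathcal O)$ to $\bar Q,\bar W,\bar T,\bar\mu$.
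\end{itemize}
Then the limits are measures and, in every Lorentz frame,
\[
|\bar T_{kl}|\le C_0\,(\bar T_{00}-\bar\mu_{12})\qquad\text{for }k,l\in\{1,2\},
\]
where $C_0$ is an absolute constant.
\end{thm}

Section \ref{sec:formal} contains the algebraic identities and Section \ref{sec:wp} the local theory of \eqref{KR}. Theorems \ref{stress} and \ref{main} are proved in Sections \ref{sec:stress} and \ref{sec:mf}. Section \ref{sec:data} provides initial data, and the appendix proves a planar lower bound.

\section{Formal Derivation}\label{sec:formal}
The two statements of this section are exact and will be used later. Put
\[
j_\alpha=\la iu,D_\alpha u\ra,\qquad \omega=da,\qquad \mathsf t_{\alpha\beta}=a_\alpha a_\beta-\tfrac12g_{\alpha\beta}a^\gamma a_\gamma .
\]

\begin{prop}\label{balance}
If $u$ solves \eqref{GL} and $\partial^\alpha a_\alpha=0$, then
\begin{equation}\label{divT}
\partial^\alpha T_{\alpha\beta}=-\lambda a^\alpha\mu_{\alpha\beta}-\lambda\omega_{\alpha\beta}j^\alpha+\lambda^2\mathsf t_{\alpha\beta}\partial^\alpha|u|^2 .
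\end{equation}
If $(a,\nu)$ solves \eqref{KR}, then also
\begin{align}
\partial_\alpha\mathcal P^\alpha&=-T^{\alpha\beta}\partial_\alpha U_\beta+\lambda a^\alpha\mu_{\alpha\beta}U^\beta-\lambda^2\mathsf t^{\alpha\beta}U_\beta\partial_\alpha|u|^2,\label{divP}\\
\partial_\alpha\mathcal J_\eps^\alpha&=\mathcal R\Big[\frac T{N\lambda},\frac\mu N\Big]-\frac\lambda N\,\mathsf t^{\alpha\beta}U_\beta\partial_\alpha|u|^2,\label{divJ}
\end{align}
where
$\mathcal R[T,\mu]=-T^{\alpha\beta}\partial_\alpha U_\beta+a^\alpha\mu_{\alpha\beta}U^\beta-\frac12\mu_{\beta\gamma}\partial_\alpha\Xi^{\alpha\beta\gamma}$.
\end{prop}

\begin{proof}
Equation \eqref{GL} reads
\[
D^\alpha D_\alpha u+\eps^{-2}(1-|u|^2)u=-2i\lambda a^\alpha D_\alpha u+\lambda^2a^\alpha a_\alpha u .
\]
Since $[D_\alpha,D_\beta]=-i\lambda\omega_{\alpha\beta}$, we get
\begin{align*}
\partial^\alpha T_{\alpha\beta}&=\la D^\alpha D_\alpha u+\eps^{-2}(1-|u|^2)u,D_\beta u\ra+\la D^\alpha u,[D_\alpha,D_\beta]u\ra\\
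&=-2\lambda a^\alpha\la iD_\alpha u,D_\beta u\ra+\tfrac12\lambda^2a^\alpha a_\alpha\partial_\beta|u|^2-\lambda\omega_{\alpha\beta}j^\alpha .
\end{align*}
Inserting $2\la iD_\alpha u,D_\beta u\ra=\mu_{\alpha\beta}+\lambda(a_\alpha\partial_\beta-a_\beta\partial_\alpha)|u|^2$ gives \eqref{divT}. Contracting with $U$ and using $\omega_{\alpha\beta}U^\beta=0$ gives \eqref{divP}. Finally $\Xi^{\alpha\beta\gamma}\partial_\alpha\mu_{\beta\gamma}=0$ because $\mu$ is closed, and \eqref{divJ} follows.
\end{proof}

Formally, suppose that $|u|\to1$, $j/\lambda\to0$, $\mu/N\to\sigma\nu$ and $T/(N\lambda)\to-\sigma\Pi$. The first line of \eqref{KR} then comes from $\partial^\alpha\la iu,\partial_\alpha u\ra=0$ and the definition of $\mu$. The normal part of \eqref{divT} becomes $\sigma H_\beta=\sigma a^\alpha\nu_{\alpha\beta}$.

A Lorentz frame is \emph{adapted} at a point if there $e_0=U$ and $\nu=e^1\wedge e^2$. In any frame, the indices $k,l,m$ run over $\{1,2\}$, and $A,B$ run over the remaining values, that is, $\{0\}$ or $\{0,3\}$.

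\begin{lem}\label{cancel}
Let $(a,\nu)$ solve \eqref{KR}. For every symmetric tensor $T$ and every skew-symmetric tensor $\mu$, in an adapted frame,
\[
|\mathcal R[T,\mu]|\le C\sum\big(|T_{AB}+g_{AB}\mu_{12}|+|T_{Al}-\nu_{lk}\mu_{Ak}|+|T_{kl}|+|\mu_{AB}|\big),
\]
with $C$ locally bounded.
\end{lem}

\begin{proof}
By linearity, it suffices to show that $\mathcal R=0$ when all terms on the right vanish. At the given point, the derivatives of $\nu$ have only mixed components $\partial_\alpha\nu_{Ak}$. For a section $X$ of $\Pi$, differentiating $X^\beta\nu_{\beta k}=0$ gives
\begin{equation}\label{dnu}
X^A\partial_\alpha\nu_{Ak}=\nu_{kl}\partial_\alpha X^l .
\end{equation}
Using $\nu_{lk}\nu_{km}=-\delta_{lm}$, we compute
\begin{align*}
\tfrac12\mu_{\beta\gamma}\partial_\alpha\Xi^{\alpha\beta\gamma}
&=\mu_{12}\partial_AU^A+\mu_{Ak}\big(U^\alpha\partial_\alpha\nu^{Ak}+\nu_{kl}\partial_lU^A+U^A\partial_\alpha\nu^{k\alpha}\big),\\
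-T^{\alpha\beta}\partial_\alpha U_\beta&=\mu_{12}\partial_AU^A+\mu_{Ak}\nu_{kl}\big(\partial^AU^l+\partial_lU^A\big).
\end{align*}
By skew-symmetry, $a^\alpha\mu_{\alpha\beta}U^\beta=-\mu_{Ak}U^Aa^k$. Hence
\[
\mathcal R=\mu_{Ak}\big(\nu_{kl}\partial^AU^l-U^\alpha\partial_\alpha\nu^{Ak}\big)-\mu_{Ak}U^A\big(a^k+\partial_\alpha\nu^{k\alpha}\big).
\]
For fixed $k$, choose a section $X$ of $\Pi$ with $X_A=\mu_{Ak}$ at the point. By \eqref{dnu}, the corresponding part of the first term is $\nu_{kl}[X,U]^l$, which is zero by integrability. Also by \eqref{dnu}, $\partial_\alpha\nu^{k\alpha}=-\nu_{kl}H^l=-a^k$. So the second term vanishes too.
\end{proof}

\section{Well-Posedness of \eqref{KR}}\label{sec:wp}
\begin{prop}
Suppose that the initial values of $a$ and $\nu$ are bounded together with all their derivatives, and that the spatial part of $da$ is initially a pointwise multiple of that of $\nu$. Then \eqref{KR} has a smooth solution with these data on $[0,t_*]\times\R^d$, for some $t_*>0$.
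\end{prop}

\begin{proof}
We reduce \eqref{KR} to a symmetric hyperbolic system. Put $V=(1,v)$. The equations $\partial^\alpha a_\alpha=0$ and $\omega(V,\cdot)=0$ are, with spatial indices $i,j$,
\[
\partial_ta_0-\partial_ia_i=0,\qquad \partial_ta_i-\partial_ia_0+v_j(\partial_ja_i-\partial_ia_j)=0 .
\]
They become symmetric after multiplication by $\left(\begin{smallmatrix}1&v^\top\\ v&I\end{smallmatrix}\right)$, which is positive definite for $|v|<1$.

If $d=2$, the remaining equation is the transport equation for $\gamma v$ in \eqref{EM}. If $d=3$, then $\Pi$ is spanned by two null vectors $\mathsf p=(1,p)$ and $\mathsf q=(1,q)$, with $p\ne q$ and $v=(p+q)/2$. Let $F_\beta=a^\alpha\nu_{\alpha\beta}$, which is orthogonal to $\Pi$. The second line of \eqref{KR} says that $\mathsf p\cdot\partial\mathsf q$ and $\mathsf q\cdot\partial\mathsf p$ both have normal part $\frac12g(\mathsf p,\mathsf q)F$. The tangential part of $\mathsf p\cdot\partial\mathsf q$ is orthogonal to $\mathsf q$, hence parallel to $\mathsf q$, and $\mathsf p\cdot\partial\mathsf q$ has no time component. The second line is therefore equivalent to
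\[
(\partial_t+p\cdot\nabla)q=\tfrac12(p\cdot q-1)(\vec F-F^0q),\qquad
(\partial_t+q\cdot\nabla)p=\tfrac12(p\cdot q-1)(\vec F-F^0p).
\]
We evaluate the right-hand sides at $p/|p|$ and $q/|q|$. They are then orthogonal to $q$ and $p$ respectively, so $|p|=|q|=1$ is preserved.

In both cases, Kato's theorem in uniformly local Sobolev spaces \cite{Kato} gives a smooth local solution. For $d=3$ it remains to check that $\omega(X,\cdot)=0$ for $X=\mathsf p-\mathsf q$. This holds initially. We have $\mathcal L_V\omega=0$, and $[V,X]$ lies in $\Pi$ and has no time component, so it is a multiple of $X$. Thus $\omega(X,\cdot)$ solves a linear homogeneous transport equation, and it stays zero.
\end{proof}

\section{The Stress Estimate}\label{sec:stress}
Throughout this section $u=u_\eps$ satisfies \eqref{crude}, $\eps$ is small, and
\[
\ell=e^{-\sqrt L}.
\]
Thus $\eps\ll\ell^n$ and $\ell\ll L^{-n}$ for every fixed $n$. We need a quantitative form of the lower bounds of \cite{Jlb,Sandier} and of the Jacobian estimate of \cite{JSo}. It is proved in the appendix.

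\begin{lem}\label{planar}
Fix $R_0\ge1$ and $b_0>0$, and let $\mathsf Q=[-R_0-1,R_0+1]^2$. Let $u\in C^2(\mathsf Q;\mathbb C)$ and $G\ge1+\int_{\mathsf Q}(\frac12|\nabla u|^2+W)$. If $\eps<\eps_0(R_0,b_0)$, there is a set $\mathcal Z$ of at most $CG$ points such that, for every Lipschitz $\psi$ supported in $[-R_0,R_0]^2$:
\begin{itemize}
\item[(i)] if $\psi=0$ on $\mathcal Z$, then $\lambda|\int\psi\mu_{12}|\le\ell^2G\Lip\psi$;
\item[(ii)] for every real vector field $b$ with $|b|\le b_0$ on the support of $\psi$,
\[
\lambda\Big|\int\psi\mu_{12}\Big|\le\frac{1+CL^{-1/2}}2\int|\psi|\,|\nabla u-i\lambda bu|^2+\ell^2G\Lip\psi .
\]
\end{itemize}
\end{lem}

Let $X,Y\in\R^{1+d}$ be constant and linearly independent. We apply (ii) on each plane parallel to $X$ and $Y$, in coordinates for which $X=\partial_1$ and $Y=\partial_2$. Integrating over the planes and using \eqref{crude}, we obtain the product estimate
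\begin{equation}\label{product}
\lambda\Big|\int\psi\,\mu(X,Y)\Big|\le\frac{1+CL^{-1/2}}2\int|\psi|\big(Q(X,X)+Q(Y,Y)\big)+C\ell^2L^2\Lip\psi .
\end{equation}
Here $\psi$ is supported in a fixed compact subset of the domain of $a$, and only its Lipschitz constant along the planes matters.

We now fix a Lorentz frame and write $z=(y,x)$, where $x=(z^1,z^2)$ and $y=(z^A)\in\R^{d-1}$. A bounded Borel set in $\R^{1+d}$ is called \emph{thin} if its $L\ell$-neighbourhood has measure at most $L^{15}\ell^2$.

\begin{lem}\label{cover}
Let $0\le\chi\in C_c^\infty(\mathcal O)$. There is a thin set $\mathcal V=\mathcal V_\eps$ such that
\[
\lambda\int\chi\mu_{12}\le\frac{1+CL^{-1/2}}2\int_{\mathcal V}\chi\,(Q_{11}+Q_{22})+o(1).
\]
\end{lem}

\begin{proof}
Choose $R_0$ so that $|x|<R_0$ on the support of $\chi$, and let $G(y)=1+\int_{\mathsf Q}(|\partial u|^2+W)(y,x)\,dx$. Cover the $y$-projection of the support by grid cubes $I$ of side $s=\ell L^{-4}$. Let $G_I$ be the average of $G$ over $I$. By \eqref{crude}, $\sum_I|I|G_I\le CL^2$.

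Let $\Delta(y,y')$ be the supremum of $|\int\psi(x)(\mu_{12}(y,x)-\mu_{12}(y',x))\,dx|$ over the $1$-Lipschitz functions $\psi$ supported in $[-R_0,R_0]^2$. We have $\partial_A\mu_{12}=\partial_1\mu_{A2}-\partial_2\mu_{A1}$ and $|\mu_{Ak}|\le|\partial u|^2$. Changing one coordinate of $y$ at a time, we see that the average of $\Delta$ over $I\times I$ is at most $CsG_I$. Hence there is $y_I\in I$ such that
\[
G(y_I)\le CG_I,\qquad \int_I\Delta(y,y_I)\,dy\le Cs|I|G_I .
\]
Let $\mathcal Z_I$ be the set given by Lemma \ref{planar} for the slice $y_I$. For $y\in I$, put
\[
\xi(y,x)=\big(1-\operatorname{dist}(x,\mathcal Z_I)/\ell\big)_+,\qquad \mathcal V=\{\xi>0\}.
\]
The function $\chi(1-\xi)(y,\cdot)$ vanishes on $\mathcal Z_I$ and is $C/\ell$-Lipschitz. Comparing the slice $y$ with the slice $y_I$ and using Lemma \ref{planar}(i), we find
\[
\lambda\Big|\int\chi(1-\xi)\mu_{12}\Big|\le\frac C\ell(\ell^2+\lambda s)\sum_I|I|G_I=o(1).
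\]
The inequality now follows from \eqref{product} with $\psi=\chi\xi$. Finally, $\mathcal V$ is a union of at most $Cs^{1-d}L^2$ sets of diameter at most $C\ell$. Its $L\ell$-neighbourhood has measure at most $Cs^{1-d}L^2(L\ell)^{d+1}\le CL^{14}\ell^2$.
\end{proof}

The next lemma is the core of the paper. It makes no reference to vortices.

\begin{lem}\label{virial}
Let $e,\kappa\ge0$ be scalar functions, $\Sigma$ an $\R^2$-valued function, and $P,P',f,f'$ vector- or matrix-valued or scalar functions, all smooth and compactly supported in $\R^{1+d}$. Suppose that
\begin{itemize}
\item[(i)] $\nabla_ye=\dv_zP+f$ and $\dv_x\Sigma=\dv_yP'+f'$;
\item[(ii)] $|\Sigma|\le C_1e$ and $|P|^2+|P'|^2\le C_1e\kappa$;
\item[(iii)] $M:=\int e\le CL^2$ and $\|f\|_{L^1}+\|f'\|_{L^1}\le CL^3$.
\end{itemize}
Then, for every thin set $\mathcal V$,
\[
\Big|\int\Sigma\Big|\le C_2\Big(\int\kappa+\int_{\mathcal V^c}e\Big)+C\frac{\log L}{\sqrt L}M+o(1),
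\]
where $C_2$ depends only on $C_1$.
\end{lem}

\begin{proof}
There are three steps. The constant $C_2$ may change from line to line.

\smallskip\noindent\textbf{1. Fisher information.}
Let $\Gamma_\eta$ be the Gaussian on $\R^{1+d}$ with covariance $\eta^2I$, for $\ell\le\eta\le L^{-5}$. A subscript $\eta$ denotes convolution with $\Gamma_\eta$. Set
\[
\varrho=1+e_\eta,\qquad \mathcal I_x=\eta^2\int\frac{|\nabla_x\varrho|^2}\varrho,\qquad \mathcal I_y=\eta^2\int\frac{|\nabla_y\varrho|^2}\varrho .
\]
We have $\eta|\nabla\Gamma_\eta|=\eta^{-1}|z|\Gamma_\eta\le L\Gamma_\eta+C\eta^{-d-1}e^{-L^2/4}$. Hence
\begin{equation}\label{grad}
\eta|\nabla\varrho|\le L\varrho .
\end{equation}
By (ii) and Cauchy--Schwarz, $\eta^2|\nabla P_\eta|^2\le C_2\,e_\eta\,\big((\eta^{-2}|z|^2\Gamma_\eta)*\kappa\big)$, and likewise for $P'$. Therefore
\begin{equation}\label{fisherP}
\eta^2\int\frac{|\nabla P_\eta|^2+|\nabla P'_\eta|^2}\varrho\le C_2\int\kappa .
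\end{equation}
Multiply the first equation in (i), after convolution, by $\eta^2\nabla_y\varrho/\varrho$. Then \eqref{grad} and \eqref{fisherP} give $\mathcal I_y\le C_2(\mathcal I_y\int\kappa)^{1/2}+C\eta L^4$, so that
\begin{equation}\label{Iy}
\mathcal I_y\le C_2\int\kappa+C/L .
\end{equation}

\smallskip\noindent\textbf{2. The virial identity.}
Fix $m\in\{1,2\}$. Multiply the second equation in (i), after convolution, by $Z=\eta^2\partial_m\log\varrho$. Integration by parts gives
\[
\int\Sigma_\eta\cdot\nabla_xZ=-\eta^2\int\partial_mP'_\eta\cdot\frac{\nabla_y\varrho}\varrho-\int f'_\eta Z .
\]
By \eqref{grad}--\eqref{Iy}, the right-hand side is at most $C_2\int\kappa+C/L$ in absolute value.

Since $\varrho=\Gamma_\eta*(1+e)$, the function $e^{|z|^2/2\eta^2}\varrho$ is the Laplace transform of a positive measure, and so is log-convex. Thus the $2\times2$ matrix
\[
\mathsf C=I+\eta^2\nabla_x^2\log\varrho
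\]
is nonnegative. Now $\partial_lZ=\mathsf C_{lm}-\delta_{lm}$ and $|\Sigma_\eta|\le C_1e_\eta$. One more integration by parts shows that
\[
\int e_\eta\operatorname{tr}\mathsf C=2M-\mathcal I_x .
\]
Using \eqref{Iy} again, we conclude that, for every $\eta\in[\ell,L^{-5}]$,
\begin{equation}\label{onescale}
\Big|\int\Sigma\Big|\le2C_1\,(2M-\mathcal I_x-\mathcal I_y)+C_2\int\kappa+C/L .
\end{equation}

\smallskip\noindent\textbf{3. Averaging over scales.}
Let $\mathcal S(\eta)=\int\varrho\log\varrho$. Since $\partial_\eta\varrho=\eta\Delta_z\varrho$, we have de Bruijn's identity
\[
\eta\,\mathcal S'(\eta)=-\mathcal I_x-\mathcal I_y .
\]
At the largest scale, $\varrho\log\varrho\le e_\eta(1+\log\|\varrho\|_\infty)$ gives $\mathcal S(L^{-5})\le CM\log L$.

At the smallest scale, let $\mathcal V'$ be the $L\ell$-neighbourhood of $\mathcal V$, which we may assume nonempty. Then $M':=\int_{\mathcal V'}\varrho\ge(1-1/L)\int_{\mathcal V}e$ and $\log(1/|\mathcal V'|)\ge2\sqrt L-15\log L$. As $\varrho\log\varrho\ge0$, Jensen's inequality on $\mathcal V'$ yields
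\[
\mathcal S(\ell)\ge M'\log\frac{M'}{|\mathcal V'|}\ge2\sqrt L\int_{\mathcal V}e-CM\log L-1 .
\]
The interval $[\ell,L^{-5}]$ has measure $\tau=\sqrt L-5\log L$ for $d\eta/\eta$. The average of $2M-\mathcal I_x-\mathcal I_y$ over it is therefore
\[
2M-\frac{\mathcal S(\ell)-\mathcal S(L^{-5})}\tau\le2\int_{\mathcal V^c}e+C\frac{M\log L+1}{\sqrt L}.
\]
Averaging \eqref{onescale} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stress}]
The nonnegative quantities $Q_{\alpha\alpha}/(N\lambda)$ and $W/(N\lambda)$ converge in $\mathcal D'$, so they are locally bounded in $L^1$. Together with \eqref{product}, this shows that all the limits are measures. The hypotheses are Lorentz invariant, so we may work in the given frame.

Fix $0\le\chi\in C_c^\infty(\mathcal O)$ and $k\in\{1,2\}$, and set
\[
e=\chi T_{00},\qquad \kappa=\chi\sum_AQ_{AA}\le2e,\qquad \Sigma_l=\chi T_{lk},\qquad \mathsf f_\beta=\partial^\alpha(\chi T_{\alpha\beta}).
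\]
By \eqref{divT} and \eqref{crude}, $\|\mathsf f\|_{L^1}\le CL^3$. Since
\begin{equation}\label{TAB}
T_{AB}=Q_{AB}+g_{AB}(Q_{00}-T_{00}),\qquad T_{Al}=Q_{Al},
\end{equation}
the definition of $\mathsf f$ can be written as
\[
\partial_Ae=\partial^B\big(\chi Q_{AB}+\chi g_{AB}Q_{00}\big)+\partial_l(\chi Q_{Al})-\mathsf f_A,\qquad
\dv_x\Sigma=-\partial^A(\chi Q_{Ak})+\mathsf f_k .
\]
Every flux on the right is bounded by an absolute constant times $\sqrt{e\kappa}$. So Lemma \ref{virial} applies with an absolute $C_1$, and $M\le CN\lambda$. For the set $\mathcal V$ of Lemma \ref{cover},
\begin{equation}\label{diffuse}
\max\Big(\frac12\int\kappa,\int_{\mathcal V^c}e\Big)\le M-\frac12\int_{\mathcal V}\chi(Q_{11}+Q_{22})\le\int\chi(T_{00}-\lambda\mu_{12})+o(N\lambda).
\end{equation}
Dividing the conclusion of Lemma \ref{virial} by $N\lambda$, we obtain $|\int\chi\,\bar T_{kl}|\le C_0\int\chi\,(\bar T_{00}-\bar\mu_{12})$ in the limit.
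\end{proof}

We record one more consequence of \eqref{diffuse}. Let $\mathsf m$ be a weak $L^2_{\rm loc}$ limit of $|Du|/\sqrt{N\lambda}$, where the norm is taken in the original frame. Since $|\mathcal V|\to0$, removing $\mathcal V$ does not change this limit. By weak lower semicontinuity, in every frame,
\begin{equation}\label{mbound}
\mathsf m^2\,dz\le C\,(\bar T_{00}-\bar\mu_{12}),
\end{equation}
where $C$ depends continuously on the frame.

\section{The Mean-Field Limit}\label{sec:mf}
\begin{proof}[Proof of Theorem \ref{main}]
We proceed in five steps. In any frame the Euclidean length of $(T_{0i})_{i\ge1}$ is at most $T_{00}$. Hence $\mathcal P$ is future causal, and $\mathcal P^0$ is locally comparable with $T_{00}$.

\smallskip\noindent\textbf{1. Crude bounds.}
By (iii), the nonnegative function $\mathcal P^0(0)/(N\lambda)$ converges in $\mathcal D'$. Hence $\int_KT_{00}(0)\le C_KN\lambda$ for compact $K\subset\R^d$, and so $\int_K(|\partial u|^2+W)(0)\le C_KL^2$. The local energy inequality for \eqref{GL} propagates the latter bound, locally uniformly in $t\in\R$. This gives \eqref{crude}. It also shows that the last terms of \eqref{divP} and \eqref{divJ} are negligible: against a smooth test function over any time interval in $[0,t_*]$, integration by parts bounds them by $C\lambda^2\eps L=o(1)$.

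Let $\phi$ be smooth and compactly supported in $[0,t_*]\times\R^d$. We claim that, uniformly in $0\le s\le t\le t_*$,
\begin{equation}\label{flux}
\lambda\Big|\int_s^t\!\!\int\phi\,\mu_{\alpha\beta}\Big|\le C\int_s^t\!\!\int|\phi|\,T_{00}+o(1).
\end{equation}
Indeed, apply \eqref{product} to $\psi=\phi\,\zeta(t')$, where $\zeta$ is an $L^4$-Lipschitz cutoff supported in $[s,t]$ and equal to $1$ on $[s+L^{-4},t-L^{-4}]$. The two remaining time intervals contribute at most $C\lambda L^{-4}L^2=o(1)$.

\smallskip\noindent\textbf{2. The energy bound.}
Let $\varphi=\xi(|x|+t)$, where $x\in\R^d$ and $\xi$ is smooth, nonincreasing, equal to $1$ on a large interval containing $[0,t_*+1]$, and eventually zero. Then $\partial_\alpha\varphi\,X^\alpha\le0$ for every future causal vector $X$. From \eqref{divP} and \eqref{flux},
\[
\int\varphi\mathcal P^0(t)\le\int\varphi\mathcal P^0(0)+C\int_0^t\!\!\int\varphi\mathcal P^0+o(1).
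\]
Gr\"onwall's lemma gives
\begin{equation}\label{apriori}
\sup_{t\le t_*}\int_KT_{00}(t)\le C_KN\lambda .
\end{equation}
By \eqref{product} and \eqref{apriori}, along a subsequence the limits $\bar Q,\bar W,\bar T,\bar\mu,\mathsf m$ of Section \ref{sec:stress} exist on $\mathcal O=(0,t_*)\times\R^d$. By \eqref{flux} and \eqref{apriori}, a time interval of length $h$ contributes at most $Ch+o(1)$ to the normalized integrals. We may therefore pass to the limit in integrals over $[0,t]\times\R^d$ against smooth test functions, for every $t$. Let $\bar{\mathcal J}$ be the limit of $\mathcal J_\eps$.

\smallskip\noindent\textbf{3. Pointwise inequalities.}
The limiting measures, including $\mathsf m^2dz$, are absolutely continuous with respect to $\bar T_{00}+dz$. We use the same letters for their densities. Apply Theorem \ref{stress} and \eqref{mbound} to a countable dense set of frames, and \eqref{product} to a countable dense set of pairs $X,Y$. By continuity, at almost every point their conclusions hold for all frames and all $X,Y$ at once. In particular
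\begin{equation}\label{pp}
|\bar\mu(X,Y)|\le\tfrac12\bar Q(X,X)+\tfrac12\bar Q(Y,Y).
\end{equation}
At such a point we choose an adapted frame. Then
\[
\mathcal X:=\bar T_{00}-\bar\mu_{12}=\Big[\tfrac12(\bar Q_{11}+\bar Q_{22})-\bar\mu_{12}\Big]+\tfrac12\sum_A\bar Q_{AA}+\bar W
\]
is a sum of nonnegative terms. With \eqref{pp} and \eqref{TAB}, this gives
\[
|\bar\mu_{AB}|+|\bar T_{AB}+g_{AB}\bar\mu_{12}|\le C\mathcal X .
\]
Taking $(X,Y)=(e_1\pm e_A,e_2)$ and $(e_1,e_2\pm e_A)$ in \eqref{pp} gives
\[
|\bar T_{Al}-\nu_{lk}\bar\mu_{Ak}|\le\mathcal X .
\]
Theorem \ref{stress} gives $|\bar T_{kl}|\le C_0\mathcal X$. Lemma \ref{cancel} now yields $|\mathcal R[\bar T,\bar\mu]|\le C\mathcal X$.

Next, $\bar{\mathcal J}$ is future causal. In the adapted frame,
\[
\bar{\mathcal J}^0=\mathcal X,\qquad \bar{\mathcal J}^1=\bar\mu_{02}-\bar Q_{01},\qquad \bar{\mathcal J}^3=-\bar Q_{03}.
\]
After a rotation in the $(e_1,e_2)$-plane, any spatial unit vector has the form $ce_1+se_3$. With $X=e_1+ce_0$ and $Y=e_3+se_0$,
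\[
\bar{\mathcal J}^0-c\bar{\mathcal J}^1-s\bar{\mathcal J}^3=\Big[\tfrac12\bar Q(X,X)+\tfrac12\bar Q_{22}-\bar\mu(X,e_2)\Big]+\tfrac12\bar Q(Y,Y)+\bar W\ge0 .
\]
(If $d=2$, take $s=0$ and omit $Y$.) Adapted frames are locally bounded. Returning to the original frame, we conclude that $\bar{\mathcal J}^0$ is locally comparable with $\mathcal X$, and that
\begin{equation}\label{closed}
|\mathcal R[\bar T,\bar\mu]|+\mathsf m^2\le C\bar{\mathcal J}^0\qquad\text{on compact subsets of }[0,t_*]\times\R^d .
\end{equation}

\smallskip\noindent\textbf{4. Gr\"onwall's lemma.}
By \eqref{divJ} and hypothesis (iii), for every test function $\varphi$ and every $t$,
\begin{equation}\label{limitid}
\mathcal E(t):=\lim\int\varphi\,\mathcal J^0_\eps(t)=\int_0^t\!\!\int\big(\partial_\alpha\varphi\,\bar{\mathcal J}^\alpha+\varphi\,\mathcal R[\bar T,\bar\mu]\big).
\end{equation}
The convergence is bounded in $t$, so $\int_0^t\mathcal E=\int_0^t\int\varphi\bar{\mathcal J}^0$. Take $\varphi$ as in Step 2. Causality and \eqref{closed} give
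\[
\mathcal E(t)\le C\int_0^t\mathcal E,\qquad \int_0^t\mathcal E\ge0 .
\]
Hence $\int_0^t\mathcal E=0$ for all $t$. Since $\varphi$ can be taken equal to $1$ on any compact set, $\bar{\mathcal J}=0$. Then \eqref{closed} and \eqref{limitid} show that $\mathcal J_\eps^0(t)\to0$ in $\mathcal D'$ for every $t$.

\smallskip\noindent\textbf{5. Identification of the limit.}
As $\mathcal X=0$, in an adapted frame $\bar Q_{AA}=0$, and hence $\bar Q_{A\beta}=0$. The inequalities of Step 3 become
\[
\bar\mu=\sigma\nu,\qquad \bar T=-\sigma\Pi,\qquad \sigma=\bar T(U,U)\ge0 .
\]
Since $\mu$ is closed, $\partial_t\mu_{ij}=\partial_i\mu_{0j}-\partial_j\mu_{0i}$. So $\mu^{\rm sp}(t)/N$ converges for every $t$, to a weakly continuous family $\bar\mu^{\rm sp}(t)$ starting from $\mu^{\rm in}$. Because $\bar\mu$ is closed and $\bar\mu(U,\cdot)=0$, this family solves $\partial_t\bar\mu^{\rm sp}+\mathcal L_v\bar\mu^{\rm sp}=0$. As $v$ is smooth and $|v|<1$, it follows that $\bar\mu^{\rm sp}(t)=(\Phi_t)_\#\mu^{\rm in}$. This determines $\sigma$, since the spatial part of $\nu$ never vanishes.

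Finally $\mathsf m=0$, so $|Du|/\lambda\to0$ in $L^1_{\rm loc}$. Using $|u|\le1+|1-|u|^2|$ and \eqref{apriori}, we get
\[
\lambda^{-1}\la iu,\partial u\ra-a=\lambda^{-1}j+(|u|^2-1)a\to0\qquad\text{in }L^1_{\rm loc}.
\]
The limits do not depend on the subsequence, so the whole family converges.
\end{proof}

\section{Existence of Well-Prepared Data}\label{sec:data}
We describe the initial vortices as fibres of a smooth map $\Psi:\R^d\to\R^2$. For $d=2$ one may take the identity. Let $\mathcal U\subset\R^2$ be a bounded open set. We assume that, on $\Psi^{-1}(\mathcal U)$, the form $d\Psi^1\wedge d\Psi^2$ is a positive multiple of the spatial part of $\nu(0)$.

\begin{prop}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $N\to\infty$, $N/\lambda\to\theta\in[0,\infty)$, and $0\le\rho\in C_c^\infty(\mathcal U)$ has mass $2\pi$;
\item[(b)] $N$ is fixed, $\theta=0$, and $\rho=\frac{2\pi}N\sum_{k=1}^N\delta_{y_k}$ with distinct $y_k\in\mathcal U$.
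\end{itemize}
Let $\mu^{\rm in}=\Psi^*(\rho\,dy^1\wedge dy^2)$, and suppose that the spatial part of $da(0)$ is $\theta\mu^{\rm in}$. Then there are smooth data satisfying hypothesis {\rm(iii)} of Theorem \ref{main}.
\end{prop}

\begin{proof}
We construct the data and then compute their energy.

\smallskip\noindent\textbf{1. Construction.}
In case (a), choose points $y_1,\dots,y_N$ in a fixed compact subset of $\mathcal U$, at mutual distances at least $cN^{-1/2}$, with $\frac{2\pi}N\sum\delta_{y_k}\to\rho$. For instance, place $\lfloor\frac N{2\pi}\int_S\rho\rfloor$ points on a regular subgrid of each grid square $S$ of side $N^{-1/4}$. Put the remaining $O(\sqrt N)$ points on a grid in a disc away from the support of $\rho$.

Let $\mathsf A=\frac1{2\pi}\rho*d\arg$, and let $y_{k(y)}$ be the point nearest to $y$. By the separation, the other points within distance $s$ of $y$ contribute $O(Ns)$ to $\sum_k|y-y_k|^{-1}$. Hence $N^{-1}\sum_{k\ne k(y)}d\arg(y-y_k)\to\mathsf A$ uniformly in case (a). In both cases, with $\theta\mathsf A=0$ if $\theta=0$,
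\begin{equation}\label{far}
\sum_{k\ne k(y)}d\arg(y-y_k)-\lambda\theta\mathsf A(y)=o(\sqrt{N\lambda})\qquad\text{uniformly in }y .
\end{equation}
The spatial part of $a(0)$ equals $\theta\Psi^*\mathsf A+d\phi$ for a smooth function $\phi$.

Extend $d\Psi^1$ and $d\Psi^2$ to space-time covectors that vanish on $U$, and let $\mathsf g(x)$ be their Gram matrix for $g$. On $\Psi^{-1}(\mathcal U)$ these covectors are normal to $\Pi$. There $\mathsf g$ is positive definite, and their wedge product is $\sqrt{\det\mathsf g}\,\nu$. Let $\vartheta(x,y)\in(-\frac\pi2,\frac\pi2)$ be the angle from $y$ to $\mathsf g(x)^{-1/2}y$. Take a smooth $\zeta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. With $w_k=\Psi-y_k$, define
\[
u(0)=e^{i\lambda\phi}\prod_{k=1}^N\big(1-\zeta(|w_k|/\eps)\big)\exp\Big(i\arg w_k+i\zeta(L|w_k|)\,\vartheta(x,w_k)\Big).
\]
We choose $\partial_tu(0)$ so that $U^\alpha D_\alpha u=0$ at $t=0$. The tubes $\{|w_k|<1/L\}$ are disjoint for small $\eps$.

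\smallskip\noindent\textbf{2. Vorticity and energy.}
Up to an exact form and an error $O(N\eps)$ in $L^1_{\rm loc}$, the spatial current is $\sum_kd\arg w_k$. Therefore
\[
\mu^{\rm sp}(0)/N\to\mu^{\rm in},\qquad \mathcal C^0(0)/N\to U^0\sqrt{\det\mathsf g}\;\rho(\Psi).
\]
The choice of $\partial_tu$ gives $\mathcal P^0=U^0(\frac12Q^\gamma_{\ \gamma}+W)$. We estimate this on a compact set, using the coarea formula on $\Psi^{-1}(\mathcal U)$.

Outside the tubes, \eqref{far} gives $|Du|\le C/\min_k|w_k|+o(\sqrt{N\lambda})$. The energy there is $O(N\log L)+o(N\lambda)=o(N\lambda)$. In the $k$-th tube, the regions $|w_k|\le\eps$ and $|w_k|\ge1/(2L)$ carry energy $O(1)$. In the region between them $|u|=1$ and
\[
Q^\gamma_{\ \gamma}=|\mathsf g^{-1/2}w_k|^{-2}+O(L/|w_k|).
\]
For a constant matrix $\mathsf g$,
\[
\frac12\int_{\eps<|w|<1/(2L)}|\mathsf g^{-1/2}w|^{-2}\,dw=2\pi\lambda\sqrt{\det\mathsf g}+O(\log L).
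\]
Freezing the smooth coefficients across a tube costs $O(1)$. Thus $\mathcal P^0(0)/(N\lambda)$ also converges to $U^0\sqrt{\det\mathsf g}\,\rho(\Psi)$, and $\mathcal J_\eps^0(0)\to0$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{planar}}
We follow the ball construction of \cite{Jlb,Sandier}. Write $\mathsf j=\la iu,\nabla u\ra$, $\mu=\curl\mathsf j$ and $\Lambda=\Lip\psi$, so that $|\psi|\le C\Lambda$. We repeatedly use
\begin{equation}\label{mod}
|u|\le1+|1-|u|^2|,\qquad \int_{\mathsf Q}|1-|u|^2|\,|\nabla u|\le3\eps G .
\end{equation}
If $G>\ell^{-6}$, then $|\int\psi\mu|\le\Lambda\int|\mathsf j|\le C\Lambda(\sqrt G+\eps G)\le C\ell^3G\Lambda$. Both claims then hold with $\mathcal Z=\emptyset$. From now on $G\le\ell^{-6}$.

\smallskip\noindent\textbf{1. Quantization.}
Consider a horizontal or vertical segment across $\mathsf Q$ that meets $\{|u|\le\frac12\}$. Either $|u|\le\frac34$ on all of it, or $|u|$ passes from $\frac12$ to $\frac34$. In both cases it carries one-dimensional energy at least $c/\eps$. So both projections of $\{|u|\le\frac12\}$ have measure $O(\eps G)$, and some square grid of mesh $C\eps G$ avoids this set.

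Let $\mathsf k=h(|u|)\,\mathsf j/|u|^2$, where $h$ is smooth, zero on $[0,\frac14]$, and one on $[\frac12,\infty)$. Then $|\curl\mathsf k|\le C|\nabla u|^2$, and $\|\mathsf k-\mathsf j\|_{L^1}\le C\eps G$ by \eqref{mod}. On each cell contained in $\mathsf Q$, with centre $z$, the integral of $\curl\mathsf k$ is $2\pi d_z$ with $d_z\in\mathbb Z$. Thus $\sum|d_z|\le CG$. Let $\mathcal Z=\{z:d_z\ne0\}$. For every Lipschitz $\xi$ supported in $[-R_0-\frac12,R_0+\frac12]^2$,
\begin{equation}\label{jac}
\Big|\int\xi\mu-2\pi\sum_{z\in\mathcal Z}d_z\xi(z)\Big|\le C\eps G^2\Lip\xi .
\end{equation}
This proves (i), and also (ii) if $\mathcal Z$ is empty.

\smallskip\noindent\textbf{2. Growth of discs.}
Let $n=\#\mathcal Z\ge1$ and $r=\eps\ell^{-15}$. Start from the closed discs of radius $r$ about the points of $\mathcal Z$. Whenever two discs meet, replace them by a disc that contains both and whose radius is the sum of their radii. While the discs are disjoint, dilate them about their centres by a common factor. Stop when the sum of the radii is $\ell^3$. The total logarithmic growth is
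\[
\tau=\log\frac{\ell^3}{nr}\in[L-25\sqrt L,\,L].
\]
The discs sweep out at most $2n$ disjoint annuli $\mathsf a=\{r_{\mathsf a}<|x-c_{\mathsf a}|<R_{\mathsf a}\}$. These contain no point of $\mathcal Z$, satisfy $r_{\mathsf a}\ge r$, and have total area at most $\pi\ell^6$. Let $\tau_{\mathsf a}=\log(R_{\mathsf a}/r_{\mathsf a})$, and let $d_{\mathsf a}$ be the sum of the enclosed $d_z$. At each moment of the growth, every point of $\mathcal Z$ lies in exactly one disc. Hence
\begin{equation}\label{sumdeg}
\sum_{\mathsf a}d_{\mathsf a}\tau_{\mathsf a}\psi(c_{\mathsf a})=\tau\sum_zd_z\psi(z)+O(L\ell^3G\Lambda).
\end{equation}

\smallskip\noindent\textbf{3. The lower bound.}
Consider an annulus with $d_{\mathsf a}\psi(c_{\mathsf a})\ne0$. Apply \eqref{jac} to
\[
\xi=\Big(\log\frac{R_{\mathsf a}}{\max(|x-c_{\mathsf a}|,r_{\mathsf a})}\Big)_+ .
\]
Since $\eps G^2/r\le\ell^3$, an integration by parts and \eqref{mod} give
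\[
2\pi|d_{\mathsf a}|\tau_{\mathsf a}\le\int_{\mathsf a}\frac{|\nabla u|}{|x-c_{\mathsf a}|}+C\ell^3\le\frac12\int_{\mathsf a}|\nabla u|^2+\pi\tau_{\mathsf a}+C\ell^3 .
\]
As $|d_{\mathsf a}|\ge1$, it follows that $\pi|d_{\mathsf a}|\tau_{\mathsf a}\le\frac12\int_{\mathsf a}|\nabla u|^2+C\ell^3$. Multiply by $|\psi(c_{\mathsf a})|$ and sum, and let $\Omega$ be the union of these annuli. Then \eqref{jac} and \eqref{sumdeg} yield
\[
\lambda\Big|\int\psi\mu\Big|\le\frac L{2\tau}\int_\Omega|\psi||\nabla u|^2+CL\ell^3G\Lambda .
\]
Finally,
\[
|\nabla u|^2\le(1+L^{-1})|\nabla u-i\lambda bu|^2+CL^3|u|^2
\]
on the support of $\psi$, while $\int_\Omega|u|^2\le\pi\ell^6+C\eps\sqrt G$. All error terms together are at most $\ell^2G\Lambda$ for small $\eps$, which proves (ii). \qed

\begin{thebibliography}{99}
\bibitem{AS} L. Ambrosio and H. M. Soner, A measure-theoretic approach to higher codimension mean curvature flows, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{25} (1997), 27--49.
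\bibitem{BNO} G. Bellettini, M. Novaga, and G. Orlandi, Time-like minimal submanifolds as singular limits of nonlinear wave equations, \emph{Physica D} \textbf{239} (2010), 335--339.
\bibitem{BCY} I. Ben-Porat, G.-Q. Chen, and D. Yuan, Supercritical mean-field limit for magnetized Hamiltonian dynamics, arXiv:2609.00598, 2026.
\bibitem{Brenier} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} \textbf{25} (2000), 737--754.
\bibitem{BMP} Y. Brenier, N. Mauser, and M. Puel, Incompressible Euler and e-MHD as scaling limits of the Vlasov--Maxwell system, \emph{Commun. Math. Sci.} \textbf{1} (2003), 437--447.
\bibitem{CJ} M. Czubak and R. L. Jerrard, Topological defects in the abelian Higgs model, \emph{Discrete Contin. Dyn. Syst.} \textbf{35} (2015), 1933--1968.
\bibitem{DavisShellard} R. L. Davis and E. P. S. Shellard, Antisymmetric tensors and spontaneous symmetry breaking, \emph{Phys. Lett. B} \textbf{214} (1988), 219--222.
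\bibitem{DS} M. Duerinckx and S. Serfaty, Mean-field dynamics for Ginzburg--Landau vortices with pinning and forcing, \emph{Ann. PDE} \textbf{4} (2018), no.~19.
\bibitem{GSJ} B. Galv\~ao-Sousa and R. L. Jerrard, Accelerating fronts in semilinear wave equations, \emph{Rend. Circ. Mat. Palermo} \textbf{64} (2015), 117--148.
\bibitem{Golse} F. Golse, The mean-field limit for a regularized Vlasov--Maxwell dynamics, \emph{Comm. Math. Phys.} \textbf{310} (2012), 789--816.
\bibitem{HKI} D. Han-Kwan and M. Iacobelli, From Newton's second law to Euler's equations of perfect fluids, \emph{Proc. Amer. Math. Soc.} \textbf{149} (2021), 3045--3061.
\bibitem{Jlb} R. L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, \emph{SIAM J. Math. Anal.} \textbf{30} (1999), 721--746.
\bibitem{J99} R. L. Jerrard, Vortex dynamics for the Ginzburg--Landau wave equation, \emph{Calc. Var.} \textbf{9} (1999), 1--30.
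\bibitem{J11} R. L. Jerrard, Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space, \emph{Anal. PDE} \textbf{4} (2011), 285--340.
\bibitem{JSo} R. L. Jerrard and H. M. Soner, The Jacobian and the Ginzburg--Landau energy, \emph{Calc. Var.} \textbf{14} (2002), 151--191.
\bibitem{JSp} R. L. Jerrard and D. Spirn, Hydrodynamic limit of the Gross--Pitaevskii equation, \emph{Comm. Partial Differential Equations} \textbf{40} (2015), 135--190.
\bibitem{Jorgens} K. J\"orgens, Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen, \emph{Math. Z.} \textbf{77} (1961), 295--308.
\bibitem{KalbRamond} M. Kalb and P. Ramond, Classical direct interstring action, \emph{Phys. Rev. D} \textbf{9} (1974), 2273--2284.
\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Rational Mech. Anal.} \textbf{58} (1975), 181--205.
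\bibitem{KS} M. Kurzke and D. Spirn, Vortex liquids and the Ginzburg--Landau equation, \emph{Forum Math. Sigma} \textbf{2} (2014), e11.
\bibitem{Laz} D. Lazarovici, A particle approximation for the relativistic Vlasov--Maxwell dynamics, arXiv:1602.07251, 2016.
\bibitem{Lin} F.-H. Lin, Vortex dynamics for the nonlinear wave equation, \emph{Comm. Pure Appl. Math.} \textbf{52} (1999), 737--761.
\bibitem{LundRegge} F. Lund and T. Regge, Unified approach to strings and vortices with soliton solutions, \emph{Phys. Rev. D} \textbf{14} (1976), 1524--1535.
\bibitem{Neu} J. C. Neu, Vortex dynamics of the nonlinear wave equation, \emph{Physica D} \textbf{43} (1990), 407--420.
\bibitem{Salvi} T. Salvi, Semi-classical limit of the massive Klein--Gordon--Maxwell system toward the relativistic Euler--Maxwell system via an adapted modulated energy method, arXiv:2502.06622, 2025.
\bibitem{Sandier} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} \textbf{152} (1998), 379--403.
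\bibitem{SS04} E. Sandier and S. Serfaty, A product-estimate for Ginzburg--Landau and corollaries, \emph{J. Funct. Anal.} \textbf{211} (2004), 219--244.
\bibitem{S17} S. Serfaty, Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations, \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 713--768.
\bibitem{S20} S. Serfaty, Mean field limit for Coulomb-type flows (appendix with M. Duerinckx), \emph{Duke Math. J.} \textbf{169} (2020), 2887--2935.
\bibitem{Stam} A. J. Stam, Some inequalities satisfied by the quantities of information of Fisher and Shannon, \emph{Information and Control} \textbf{2} (1959), 101--112.
\bibitem{VS} A. Vilenkin and E. P. S. Shellard, \emph{Cosmic Strings and Other Topological Defects}, Cambridge University Press, 1994.
\end{thebibliography}
\end{document}
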